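\documentclass{article}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[section]

\newcommand{\calP}{\mathcal{P}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Fluctuations of random matchings in linear triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a uniformly random matching of an $n$-vertex $d$-regular linear $k$-uniform hypergraph. In 1998, Kahn and Kim conjectured that the variance of $|M|$ is $(1+o_d(1))n/(k^2d^{1/k})$, and proved this for $k=2$. The companion conjecture of Kahn, that every vertex is uncovered with probability $(1+o_d(1))d^{-1/k}$, was disproved by Lee for all $k\geq3$.

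In this paper, we prove the variance conjecture for $k=3$, with no assumption relating $n$ to $d$, and show that $|M|$ is asymptotically normal. The main step is a Poincar\'e inequality, with an absolute constant, for the random matching of an arbitrary linear $3$-uniform hypergraph. It shows that the Glauber dynamics mixes rapidly and that matchings can be approximately counted in polynomial time in every such hypergraph, although correlation decay fails once the degrees exceed five. We also prove that Kahn's conjecture holds at every vertex of every Steiner triple system and every Latin square.
\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, a $k$-graph is a $k$-uniform hypergraph, and it is \emph{linear} if any two of its edges have at most one common vertex. For a $k$-graph $H$, let $\calM(H)$ be the set of its matchings, including the empty one. By the \emph{random matching} of $H$ we mean a uniformly random $M\in\calM(H)$, and we write $\calP_H(\overline v)$ for the probability that $M$ leaves the vertex $v$ uncovered.

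Random matchings in graphs are well understood. Heilmann and Lieb~\cite{HL} proved that the matching polynomial has only real zeros, so that there is no phase transition. Godsil~\cite{Godsil} and Kahn~\cite{KahnNormal} used this to obtain normal laws for $|M|$. Jerrum and Sinclair~\cite{JS} showed that the matchings of any graph can be approximately sampled and counted in polynomial time. Behind these results is the fact that the union of two matchings consists of paths and cycles, which has no analogue for $k\geq3$. Nevertheless, Kahn and Kim expected regular linear hypergraphs to behave like regular graphs.

\begin{conjecture}[Kahn~\cite{Kahn95}, Kahn and Kim~\cite{KK}]\label{conj:kk}
Fix $k\geq2$, and let $M$ be the random matching of an $n$-vertex $d$-regular linear $k$-graph $H$. Then
\begin{enumerate}
\item[$(a)$] $\calP_H(\overline v)=(1+o_d(1))d^{-1/k}$ for every $v\in V(H)$,
\item[$(b)$] $\Var|M|=(1+o_d(1))\frac{n}{k^2d^{1/k}}$.
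\end{enumerate}
\end{conjecture}

Kahn and Kim~\cite{KK} proved both statements for $k=2$. Lee~\cite{Lee} disproved $(a)$ for every $k\geq3$. For $k=3$, his construction exploits the recursion $x\mapsto1/(1+(d-1)x^2)$ for the vacancy probability on a hypertree, whose fixed point is repelling when $d\geq6$. Thus the remote parts of a hypergraph can almost determine whether a given vertex is covered.

This does not decide $(b)$, but it rules out the correlation decay on which the proof for graphs is based. Subsequent work has used enumeration instead. Gupta~\cite{Gupta} showed that the average of $\calP_H(\overline v)$ is $O(\log\log d/\log d)$. Under the additional assumption $d\geq n^{\ve}$, Lee~\cite{Lee2} showed that this average is $(1+o(1))d^{-1/k}$ and that $\Var|M|=o(n^2d^{-2/k})$. The latter bound is roughly the square of the conjectured value.

Our main result is that $(b)$ is true for $k=3$, in spite of the failure of $(a)$.

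\begin{theorem}\label{thm:main}
Let $M$ be the random matching of an $n$-vertex $d$-regular linear $3$-graph. As $d\to\infty$, the following hold uniformly over all $n$ and all such $3$-graphs.
\begin{enumerate}
\item[$\bullet$] $\Var|M|=\left(1+O(d^{-1/6}\log d)\right)\dfrac{n}{9d^{1/3}}$.
\item[$\bullet$] $(|M|-\E|M|)/\sqrt{\Var|M|}$ converges in distribution to a standard normal variable.
\end{enumerate}
\end{theorem}

We deduce this from a theorem about all linear $3$-graphs, regular or not. For a matching $M$, let $U(M)$ be the set of uncovered vertices, and let $A(M)$ be the set of \emph{available} edges, those contained in $U(M)$. For $\Phi\colon\calM(H)\to\R$ and $e\in A(M)$, put $\nabla_e\Phi(M)=\Phi(M+e)-\Phi(M)$.

\begin{theorem}\label{thm:poincare}
Let $M$ be the random matching of a linear $3$-graph $H$, and let $C_0=12001$. Then every $\Phi\colon\calM(H)\to\R$ satisfies
\[
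\Var\Phi(M)\leq C_0\,\E\sum_{e\in A(M)}\left(\nabla_e\Phi(M)\right)^2 .
\]
\end{theorem}

The \emph{Glauber dynamics} on $\calM(H)$ picks an edge uniformly at random and, with probability $1/2$, adds or deletes it, provided that the result is a matching. Theorem~\ref{thm:poincare} says that its spectral gap is $\Omega(1/|E(H)|)$. This extends the counting theorem of Jerrum and Sinclair from graphs to linear $3$-graphs.

\begin{corollary}\label{cor:fpras}
On every $n$-vertex linear $3$-graph $H$, the Glauber dynamics has mixing time $O(|E(H)|\,n\log n)$. There is a fully polynomial randomized approximation scheme for the number of matchings in a linear $3$-graph.
\end{corollary}

For comparison, correlation decay gives a fully polynomial approximation scheme for $3$-graphs of maximum degree at most four~\cite{LL,SYZ}, and reaches its critical point at degree five~\cite{SYZ}. The closest result we know that is independent of the degrees is due to Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ}. Applied to the line graph of a linear $3$-graph, their eigenvalue criterion gives rapid mixing when each matching has weight $\lambda^{|M|}$ with $\lambda<1/2$. The uniform distribution corresponds to $\lambda=1$.

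Finally, Lee~\cite{Lee} suggested that Conjecture~\ref{conj:kk}$(a)$ should survive when $d$ is polynomial in $n$, with partial transversals of Latin squares as a motivating example. His precise conjecture allowed large codegrees and turned out to be false, and the pointwise estimate was obtained only for symmetric examples such as group multiplication tables~\cite{Lee2}. We prove it for all sufficiently dense regular linear $3$-graphs.

\begin{theorem}\label{thm:pointwise}
Let $H$ be an $n$-vertex $d$-regular linear $3$-graph, where $d\to\infty$ and $n=o(d^{4/3}/\log^2d)$. Then $\calP_H(\overline v)=(1+o(1))d^{-1/3}$ uniformly over $v\in V(H)$.
\end{theorem}

This covers every Steiner triple system, where $n=2d+1$, and the $3$-graph on the rows, columns and symbols of every Latin square, where $n=3d$.

To prove Theorem~\ref{thm:poincare}, we use the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP}. One expands the square of the generator of a Markov chain, and pairs of commuting moves contribute a sum of squares. For the Glauber dynamics, discarding these squares leads to the condition $\lambda<1/2$ above. We therefore add moves that exchange an edge for an intersecting one, as in~\cite{JS,DG}. The exchanges produce a gain when $\nabla_eF$ varies between intersecting edges. When it varies little, we obtain a gain by testing the moves that cover a vertex $v$ against the average of $\nabla_eF$ over the available edges at $v$. Combining the two gains reduces the theorem to an explicit quadratic inequality at a single vertex.

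\paragraph{Organization.}
We prove Theorem~\ref{thm:poincare} and Corollary~\ref{cor:fpras} in Section~\ref{sec:poincare}. In Section~\ref{sec:vacancy}, we show that the vertices of an edge are uncovered almost independently, and prove Theorem~\ref{thm:pointwise}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:variance}, and Section~\ref{sec:concluding} contains some remarks. Logarithms are natural and all implicit constants are absolute.

\section{A Poincar\'e inequality for random matchings}\label{sec:poincare}

\subsection{Moves and squares}

Fix a linear $3$-graph $H$ and a function $F\colon\calM(H)\to\R$. We write $e\sim f$ if $e$ and $f$ are distinct intersecting edges. The following quantities depend on a matching $M$, which we usually omit from the notation. In their definitions, all edges belong to $A(M)$ and all vertices belong to $U(M)$. Put
\[
g_e=\nabla_eF(M),\qquad \ell_e=\sum_{f\sim e}(g_e-g_f),\qquad S_v=\sum_{e\ni v}g_e .
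\]
For an ordered pair $(a,f)$ of disjoint edges, put $h_{af}=g_f(M+a)-g_f(M)$. For an edge $a$ and a vertex $v\notin a$, put
\[
J_{va}=\{e: v\in e,\ e\sim a\},\qquad W_{va}=\sum_{e\in J_{va}}(g_e-g_a).
\]
By linearity, $|J_{va}|\leq3$. For any of these arrays, $\|\cdot\|^2$ is the sum of the squares of its entries over all $M$ and all indices, and $\langle\cdot,\cdot\rangle$ is the corresponding inner product. For instance, $\|F\|^2=\sum_MF(M)^2$ and $\|g\|^2=\sum_M\sum_{e\in A(M)}g_e(M)^2$.

Let $s\in\{0,1\}$. There are three kinds of \emph{moves} at a matching $M$:
\begin{enumerate}
\item[$\bullet$] add an edge $e\in A(M)$, at rate $6$,
\item[$\bullet$] delete an edge $a\in M$, at rate $6$,
\item[$\bullet$] exchange an edge $a\in M$ for an edge $e\in A(M-a)$ with $e\sim a$, at rate $s$.
\end{enumerate}
If the move $\mu$ has rate $r$ and leads from $M$ to $M'$, put $x_\mu=r(F(M')-F(M))$. Define $L_sF(M)=\sum_\mu x_\mu$, where the sum is over all moves at $M$. The operator $L_s$ is symmetric and its kernel consists of the constant functions. For $v\in U(M)$, the sum of $x_\mu$ over the moves that cover $v$ is
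\[
D_v(M)=6S_v(M)+s\sum_{a\in M}W_{va}(M-a).
\]

\begin{lemma}\label{lem:bochner}
For $s\in\{0,1\}$, we have
\[
\|L_sF\|^2\geq36\|h\|^2+\|6g+s\ell\|^2+\|D\|^2-s\|W\|^2-72\|g\|^2 .
\]
\end{lemma}

\begin{proof}
We expand $\|L_sF\|^2=\sum_M\sum_{\mu,\nu}x_\mu x_\nu$. The \emph{support} of a move is the union of the edges that it adds or deletes.

Two moves with disjoint supports can be performed and undone independently. They generate a square of four matchings, on which $F$ takes values $F_{00},F_{10},F_{01},F_{11}$, say. If their rates are $r$ and $r'$, then the terms belonging to the four corners of this square add up to
\[
2rr'(F_{11}-F_{10}-F_{01}+F_{00})^2\geq0 .
\]
The squares that involve no exchange contribute exactly $36\|h\|^2$. We discard the other squares.

It remains to consider pairs of moves with intersecting supports, including the pairs with $\mu=\nu$. Let $R_\mu\subseteq M\cup U(M)$ consist of the edge that $\mu$ removes, if any, and the vertices of $U(M)$ that $\mu$ covers. The supports of $\mu$ and $\nu$ intersect if and only if $R_\mu\cap R_\nu\neq\emptyset$. Let $t_{\mu\nu}$ be the number of pairs $(a,v)\in M\times U(M)$ with $a,v\in R_\mu\cap R_\nu$. We claim that
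\begin{equation}\label{eq:conflict}
\mathbf 1[R_\mu\cap R_\nu\neq\emptyset]=|R_\mu\cap R_\nu|-t_{\mu\nu}-2\cdot\mathbf 1[\mu=\nu\text{ is an addition}].
\end{equation}
Indeed, two distinct moves never add the same edge. So if $\mu\neq\nu$, then by linearity $R_\mu\cap R_\nu$ contains at most one vertex and at most one edge, and \eqref{eq:conflict} follows. If $\mu=\nu$, then the right-hand side is $1-0-0$ for a deletion, $3-0-2$ for an addition and $3-2-0$ for an exchange.

The sum of $x_\mu$ over the moves with $a\in R_\mu$ is $-(6g_a+s\ell_a)(M-a)$. Over the moves with $v\in R_\mu$ it is $D_v(M)$, and over the moves with $a,v\in R_\mu$ it is $sW_{va}(M-a)$. Multiplying \eqref{eq:conflict} by $x_\mu x_\nu$ and summing over $M,\mu,\nu$ therefore gives $\|6g+s\ell\|^2+\|D\|^2-s\|W\|^2-72\|g\|^2$.
\end{proof}

\subsection{An inequality at a single vertex}

We now isolate the numerical part of the argument. All decimals in equalities are exact. Set
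\[
c_0=0,\qquad c_1=1.3,\qquad c_2=1.8,\qquad c_d=2.16\quad(d\geq3).
\]
Put $\kappa_0=0$, and for $d\geq1$ define $\kappa_d=c_d/d$ and
\begin{align*}
\Gamma_d&=d\left(12c_d-12-3(c_{d-1}-0.7)^2\right)-c_d^2,\\
\Delta_d&=d\left(10.2+2\kappa_{d-1}\right)-12-3(\kappa_{d-1}+0.7)^2 .
\end{align*}
The first few values are as follows.
\[
\begin{array}{c|ccccc}
d&1&2&3&4&5\\ \hline
\Gamma_d&0.44&13.8&26.2044&25.4352&32.9604\\
\Delta_d&-3.27&1.6&16.32&28.5108&39.7872
\end{array}
\]
Let $m,y_1,\dots,y_d$ be real numbers with $\sum_ey_e=0$, and put $N=\sum_ey_e^2$. For $J\subseteq[d]$ of size $j\in\{1,2,3\}$, define
\[
Y_J=\sum_{e\in J}y_e,\qquad Q_J=\sum_{\{e,f\}\subseteq J}(y_e-y_f)^2,\qquad
\rho_J=(c_{d-1}-c_{d-j})m+\Bigl(\kappa_{d-j}-\frac{\kappa_{d-1}}j\Bigr)Y_J .
\]
The \emph{cost} of $J$ is
\[
\chi(J)=\Bigl(1.5-\frac{2\kappa_{d-1}}{j}\Bigr)Q_J+\omega_J\rho_J^2,
\qquad\text{where }\omega_J=\begin{cases}2.01&\text{if }j=d,\\2.8&\text{if }j<d.\end{cases}
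\]
Singletons have cost zero, and all costs are nonnegative.

\begin{lemma}\label{lem:vertex}
Let $\calJ$ be a multiset of nonempty subsets of $[d]$ of size at most three, such that every pair is contained in at most four members of $\calJ$. Then
\[
\sum_{J\in\calJ}\chi(J)\leq(\Gamma_d-0.04d)m^2+\Delta_dN .
\]
\end{lemma}

\begin{proof}
The letter $P$ will denote a pair. Summing over all pairs in $[d]$, we have
\begin{equation}\label{eq:pairs}
\sum_PQ_P=dN,\qquad\sum_PY_P=0,\qquad\sum_PY_P^2=(d-2)N .
\end{equation}
For a triple $J$, we have
\begin{equation}\label{eq:triples}
Q_J=\sum_{P\subset J}Q_P,\qquad4Y_J^2=\sum_{P\subset J}(3Y_P^2-Q_P).
\end{equation}
If $d=1$, then $N=0$ and the total cost is zero. For $2\leq d\leq5$, the lemma follows by comparing the bounds below with the table.

\medskip\noindent\textbf{Case $d=2$.} The only pair has cost $0.2\cdot2N+2.01(1.3m)^2$. The total cost is at most $13.5876m^2+1.6N$.

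\medskip\noindent\textbf{Case $d=3$.} The triple has cost $0.9\cdot3N+2.01(1.8m)^2=6.5124m^2+2.7N$. A pair has cost $0.6Q_P+2.8(0.5m+0.85Y_P)^2$, so by \eqref{eq:pairs} the three pairs together cost $2.1m^2+3.823N$. If the triple occurs $i$ times, then each pair occurs at most $4-i$ times. Hence the total cost is at most
\[
4(6.5124m^2+3.823N)=26.0496m^2+15.292N .
\]

\noindent\textbf{Case $d=4$.} A pair has cost $0.78Q_P+2.8(0.36m+0.54Y_P)^2$, so \eqref{eq:pairs} gives
\[
4\sum_P\chi(P)=8.70912m^2+19.01184N .
\]
Let $J=[4]\setminus\{f\}$ and $y=y_f$. Then $Q_J=3N-4y^2$, $\sum_{P\subset J}Y_P=-2y$, $\sum_{P\subset J}Y_P^2=N$ and $\chi(J)=1.02Q_J+2.8(0.86m-1.06y)^2$. Therefore
\[
\chi(J)-\sum_{P\subset J}\chi(P)=0.98224m^2-2.92768my+2.18608y^2-0.09648N\leq(m-1.5y)^2 .
\]
The inequality holds because $N\geq y^2$ and the form $0.01776m^2-0.07232my+0.1604y^2$ is positive definite. We replace every triple in $\calJ$ by its three pairs. As each triple occurs at most four times, this lowers the total cost by at most $4\sum_f(m-1.5y_f)^2=16m^2+9N$. Afterwards each pair occurs at most four times. Hence the original cost is at most $24.71m^2+28.02N$.

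\medskip\noindent\textbf{Case $d=5$.} A pair has cost $0.96Q_P+0.567Y_P^2$. For a triple, we use $(m+2Y)^2\leq6m^2+4.8Y^2$ and \eqref{eq:triples} to obtain
\begin{align*}
\chi(J)=1.14Q_J+0.36288(m+2Y_J)^2&\leq2.19m^2+1.14Q_J+1.76Y_J^2\\
&=\sum_{P\subset J}\left(0.73m^2+0.7Q_P+1.32Y_P^2\right).
\end{align*}
Hence the total cost is at most $4\sum_P(0.73m^2+0.96Q_P+1.32Y_P^2)=29.2m^2+35.04N$.

\medskip\noindent\textbf{Case $d\geq6$.} Now $\rho_J=q_jY_J$, where
\[
q_2=\frac{1.08d}{(d-1)(d-2)}\leq\frac{1.296}{d-2},\qquad q_3=\frac{1.44d}{(d-1)(d-3)}\leq\frac{1.728}{d-3}.
\]
By \eqref{eq:triples}, every $J$ has cost at most $\sum_{P\subseteq J}\left(1.5Q_P+6.3Y_P^2/(d-3)^2\right)$. So the total cost is at most
\[
\Bigl(6d+\frac{25.2(d-2)}{(d-3)^2}\Bigr)N\leq(6d+11.2)N .
\]
On the other hand, $\Delta_d\geq10.2d+4.32-12-3(1.132)^2\geq10.2d-11.6\geq6d+11.2$, and $\Gamma_d=7.5252d-4.6656\geq0.04d$. This completes the proof.
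\end{proof}

\subsection{Proof of Theorem~\ref{thm:poincare}}

The theorem follows by duality from the next lemma.

\begin{lemma}\label{lem:coercive}
Every $F\colon\calM(H)\to\R$ satisfies $\|6g+\ell\|^2\leq C_0\|L_1F\|^2$.
\end{lemma}

\begin{proof}
For a matching $M$ and $v\in U(M)$, let $d_v$ be the number of available edges containing $v$. When $d_v\geq1$, put
\[
m_v=S_v/d_v,\qquad y_{ve}=g_e-m_v\quad(v\in e\in A(M)),\qquad N_v=\sum_{e\ni v}y_{ve}^2 .
\]
For fixed $M$, sums over $e$ range over $A(M)$, sums over $v$ range over the vertices with $d_v\geq1$, and sums over $(v,a)$ range over the pairs with $J_{va}\neq\emptyset$. Inside such sums we abbreviate $d_v,m_v,y_{ve},N_v,J_{va},|J_{va}|$ to $d,m,y_e,N,J,j$, and use the notation of the previous subsection. Let $Q$ be the sum of $(g_e-g_f)^2$ over the unordered pairs $e\sim f$ of available edges. By linearity,
\begin{equation}\label{eq:basic}
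\ell_e=\sum_{v\in e}d_vy_{ve},\qquad Q=\sum_eg_e\ell_e=\sum_vdN,\qquad3\sum_eg_e^2=\sum_v(dm^2+N).
\end{equation}

Our first claim removes all terms that involve $g$ at two different matchings. Put $\beta_i=i\kappa_i^2/12$, so that $\beta_0=0$ and $\beta_i\leq0.141$ for all $i$. Define
\begin{align*}
T_{va}&=2W_{va}\left(c_{d-j}m-\kappa_{d-j}Y_J\right)-(1+\beta_{d-j})W_{va}^2,\\
T(M)&=\sum_e\ell_e^2+12Q-36\sum_eg_e^2+\sum_v(12dc_d-c_d^2)m^2+\sum_{(v,a)}T_{va}.
\end{align*}

\begin{claim}\label{clm:local}
$\|L_1F\|^2\geq\sum_MT(M)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:local}]
For $v\in U(M)$, let $\xi_v(M)=\kappa_{d_v}S_v$. In Lemma~\ref{lem:bochner} with $s=1$, we use $D_v^2\geq2D_v\xi_v-\xi_v^2$. After renaming $M-a$ as $M$ in the terms that come from exchanges, this gives
\[
\|D\|^2\geq\sum_M\Bigl(\sum_v(12dc_d-c_d^2)m^2+2\sum_{(v,a)}W_{va}\,\xi_v(M+a)\Bigr).
\]
The edges at $v$ that remain available for $M+a$ are the $d-j$ edges $f\ni v$ outside $J$. Summing over these edges, we have
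\[
\xi_v(M+a)=\kappa_{d-j}\sum_f(g_f+h_{af})=c_{d-j}m-\kappa_{d-j}Y_J+\kappa_{d-j}\sum_fh_{af}.
\]
We divide each term $36h_{af}^2$ of $36\|h\|^2$ equally among the three vertices of $f$. The terms involving $h$ that belong to $(v,a)$ then add up to
\[
\sum_f\left(12h_{af}^2+2\kappa_{d-j}W_{va}h_{af}\right)\geq-\beta_{d-j}W_{va}^2 .
\]
Finally, $\sum_e(6g_e+\ell_e)^2-72\sum_eg_e^2=\sum_e\ell_e^2+12Q-36\sum_eg_e^2$ by \eqref{eq:basic}. This proves the claim.
\end{proof}

Now fix $M$. For $v\in e\in A(M)$, put $\zeta_{ve}=c_{d-1}m-\kappa_{d-1}y_e$.

\begin{claim}\label{clm:fans}
We have
\[
\sum_{(v,a)}T_{va}\geq2\sum_e\ell_e\sum_{v\in e}\zeta_{ve}+2\sum_vd\kappa_{d-1}N-5.996Q-\sum_{(v,a)}\chi(J).
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:fans}]
For $e\in J$, we have $g_e-g_a=W_{va}/j+(y_e-Y_J/j)$. Moreover, $\sum_{e\in J}(y_e-Y_J/j)^2=Q_J/j$. It follows that
\[
W_{va}\left(c_{d-j}m-\kappa_{d-j}Y_J\right)=\sum_{e\in J}(g_e-g_a)\zeta_{ve}+\frac{\kappa_{d-1}}jQ_J-W_{va}\rho_J .
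\]
Since $1/\omega_J\leq0.499-\beta_{d-j}$, we have $2W_{va}\rho_J\leq(0.499-\beta_{d-j})W_{va}^2+\omega_J\rho_J^2$. Hence
\begin{equation}\label{eq:fan}
T_{va}\geq2\sum_{e\in J}(g_e-g_a)\zeta_{ve}-\chi(J)+1.5Q_J-1.499W_{va}^2 .
\end{equation}
We sum this over $(v,a)$. For fixed $v\in e$, the sum of $g_e-g_a$ over the edges $a\sim e$ with $v\notin a$ is $\ell_e-dy_e$. Also $\sum_{e\ni v}y_e\zeta_{ve}=-\kappa_{d-1}N$. So the first term of \eqref{eq:fan} yields the first two terms in the claim.

For $e\sim f$, let $t_{ef}$ be the number of available edges meeting both $e\setminus f$ and $f\setminus e$. Let $Q'$ be the sum of $t_{ef}(g_e-g_f)^2$ over the unordered pairs $e\sim f$. Then $\sum_{(v,a)}Q_J=Q'$. Next, we have
\[
W_{va}^2=j\sum_{e\in J}(g_e-g_a)^2-Q_J,\qquad\text{and}\qquad\sum_{v\in e\setminus a}|J_{va}|=2+t_{ea}\quad\text{whenever }e\sim a .
\]
Thus $\sum_{(v,a)}W_{va}^2=(4Q+2Q')-Q'=4Q+Q'$. The last two terms of \eqref{eq:fan} therefore add up to $1.5Q'-1.499(4Q+Q')\geq-5.996Q$. This proves the claim.
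\end{proof}

Put $b_e=\sum_{v\in e}(\zeta_{ve}-0.7g_e)$. By \eqref{eq:basic},
\begin{equation}\label{eq:square}
\sum_e\Bigl(\ell_e^2+2\ell_e\sum_{v\in e}\zeta_{ve}\Bigr)=\sum_e(\ell_e+b_e)^2-\sum_eb_e^2+4.2Q .
\end{equation}
As $\zeta_{ve}-0.7g_e=(c_{d-1}-0.7)m-(\kappa_{d-1}+0.7)y_e$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:b}
\sum_eb_e^2\leq3\sum_v\left(d(c_{d-1}-0.7)^2m^2+(\kappa_{d-1}+0.7)^2N\right).
\end{equation}
We substitute Claim~\ref{clm:fans}, \eqref{eq:square} and \eqref{eq:b} into the definition of $T(M)$. The total coefficient of $Q$ is $12+4.2-5.996=10.2+0.004$. Using \eqref{eq:basic} and the definitions of $\Gamma_d$ and $\Delta_d$, we obtain
\[
T(M)\geq\sum_e(\ell_e+b_e)^2+0.004Q+\sum_v\Bigl(\Gamma_dm^2+\Delta_dN-\sum_a\chi(J_{va})\Bigr).
\]
For two edges $e,f$ containing $v$, linearity allows at most four edges that meet both $e\setminus\{v\}$ and $f\setminus\{v\}$. So Lemma~\ref{lem:vertex} applies to the sets $J_{va}$ at each vertex $v$. Since $Q\geq\sum_vN$, we conclude that
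\[
T(M)\geq\sum_e(\ell_e+b_e)^2+0.004\sum_v(dm^2+N)=\sum_e(\ell_e+b_e)^2+0.012\sum_eg_e^2 .
\]
By Claim~\ref{clm:local}, it follows that $\|L_1F\|^2\geq\|\ell+b\|^2+0.012\|g\|^2$. Finally, $|c_{d-1}-0.7|$ and $\kappa_{d-1}+0.7$ are at most $2$, so \eqref{eq:basic} and \eqref{eq:b} give $\|b\|\leq6\|g\|$. Hence
\[
\|6g+\ell\|^2\leq\left(\|\ell+b\|+12\|g\|\right)^2\leq\Bigl(1+\frac{144}{0.012}\Bigr)\|L_1F\|^2=C_0\|L_1F\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
We may assume that $\Phi$ has mean zero. Then $\Phi=-L_1F$ for some $F$. Pairing each move with its reverse, we get
\[
\|\Phi\|^2=\sum_M\Bigl(6\sum_e(\nabla_e\Phi)g_e+\sum_{\{e,f\}:\,e\sim f}(\nabla_e\Phi-\nabla_f\Phi)(g_e-g_f)\Bigr)=\langle\nabla\Phi,6g+\ell\rangle .
\]
By Lemma~\ref{lem:coercive}, this is at most $\sqrt{C_0}\,\|\nabla\Phi\|\,\|\Phi\|$. Thus $\|\Phi\|^2\leq C_0\|\nabla\Phi\|^2$, and we divide by $|\calM(H)|$.
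\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fpras}]
The Glauber dynamics is lazy and symmetric, with Dirichlet form $\frac1{2|E(H)|}\E\sum_{e\in A(M)}(\nabla_e\Phi)^2$. Its spectral gap $\gamma$ is therefore at least $1/(2C_0|E(H)|)$. From any starting point, it is within total variation distance $\ve$ of uniform after $\gamma^{-1}\log(|\calM(H)|/\ve)$ steps~\cite[Chapter~12]{LP}, and $|\calM(H)|\leq n^n$.

Counting reduces to sampling in the usual way~\cite{JVV}. Delete the edges of $H$ one at a time, which preserves linearity. The ratio of two consecutive numbers of matchings is the probability that a random matching avoids a given edge. It lies in $[1/2,1]$, so it can be estimated to relative error $\ve/(2|E(H)|)$ from polynomially many samples.
\end{proof}

For Theorem~\ref{thm:main} we need a refinement, since Theorem~\ref{thm:poincare} gives only $\Var|M|=O(n)$. Let $C_1=2C_0+1$.

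\begin{proposition}\label{prop:refined}
Let $M$ be the random matching of a linear $3$-graph. Suppose that
\[
\nabla_e\Phi(M)=\sum_{v\in e}\phi_v(M)+r_e(M)
\]
for every matching $M$ and every $e\in A(M)$. Then
\[
\Var\Phi\leq C_1\,\E\Bigl[\sum_{v\in U(M)}\phi_v^2+\sum_{e\in A(M)}r_e^2\Bigr].
\]
\end{proposition}

\begin{proof}
Assume that $\Phi$ has mean zero, and write $\Phi=-L_0F$, where $F$ has mean zero. By Theorem~\ref{thm:poincare}, $6\|g\|^2=\langle F,\Phi\rangle\leq\sqrt{C_0}\,\|g\|\,\|\Phi\|$, so $36\|g\|^2\leq C_0\|\Phi\|^2$. Lemma~\ref{lem:bochner} with $s=0$ gives $36\|S\|^2\leq\|\Phi\|^2+36\|g\|^2$. Therefore
\[
\|\Phi\|^2=6\langle\nabla\Phi,g\rangle=\langle\phi,6S\rangle+\langle r,6g\rangle\leq\left(\|\phi\|^2+\|r\|^2\right)^{1/2}\sqrt{C_1}\,\|\Phi\| .\qedhere
\]
\end{proof}

\section{Approximate independence of uncovered vertices}\label{sec:vacancy}

Let $M$ be the random matching of a linear $3$-graph $H$, and write $U=U(M)$. For $S\subseteq V(H)$, let $I_S$ be the indicator of the event $S\subseteq U$, and let $p_S=\E I_S>0$. We write $p_v=\calP_H(\overline v)$ and $p_{vw}=p_{\{v,w\}}$. Deleting an edge $e$ is a bijection from the matchings containing $e$ to those for which $e$ is available. Hence $p_e$ is also the probability that $e\in M$, and
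\begin{equation}\label{eq:balance}
p_v+\sum_{e\ni v}p_e=1 .
\end{equation}

\subsection{The available edges at an uncovered vertex}

A subscript $u$ on $\E$, $\Var$ or $\Cov$ means that we condition on $u\in U$. Under this condition, $M$ is the random matching of the linear $3$-graph $H-u$. Let
\[
X_u=\sum_{e\ni u}I_{e\setminus\{u\}} .
\]
By \eqref{eq:balance}, we have $1+\E_uX_u=1/p_u$. For $i\in\{1,2\}$, let $\calS_i(u)$ be the family of all $i$-element subsets of the sets $e\setminus\{u\}$ with $e\ni u$.

\begin{lemma}\label{lem:moments}
For every vertex $u$, every $i\in\{1,2\}$ and all real numbers $a_S$,
\begin{equation}\label{eq:link}
\Var_u\sum_{S\in\calS_i(u)}a_SI_S\leq2C_1\sum_{S\in\calS_i(u)}a_S^2\,\E_uI_S .
\end{equation}
In particular, $\Var_uX_u\leq2C_1/p_u$. Moreover, $\E_u(X_u-\E_uX_u)^4=O(p_u^{-2})$.
\end{lemma}

\begin{proof}
By linearity, the members of $\calS_i(u)$ are pairwise disjoint, and each of them meets each edge of $H-u$ in at most one vertex. So \eqref{eq:link} follows from Proposition~\ref{prop:refined} in $H-u$, with $r=0$, with $\phi_v=-a_SI_S$ for $v\in S\in\calS_i(u)$, and with $\phi_v=0$ for all other $v$.

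Let $Z=X_u-\E_uX_u$. Let $K$ be the union of the members of $\calS_2(u)$ contained in $U$, so that $|K|=2X_u$. If an available edge $f$ of $H-u$ meets $K$ in $t$ vertices, then
\[
\nabla_f(Z^2)=(Z-t)^2-Z^2=t(1-2Z)+t(t-1).
\]
We apply Proposition~\ref{prop:refined} with $\phi_v=(1-2Z)\mathbf 1[v\in K]$ and $r_f=t(t-1)$. By linearity, at most $\binom{|K|}2$ edges have $r_f\neq0$. Since $X_u\leq1/p_u+|Z|$ and $\E_uZ^2=O(1/p_u)$, we obtain
\[
\E_uZ^4\leq(\E_uZ^2)^2+C_1\E_u\left[2X_u(1-2Z)^2+72X_u^2\right]=O\left(p_u^{-2}+\E_u|Z|^3\right).
\]
The last assertion follows from $|Z|^3\leq\ve Z^4+Z^2/\ve$, with $\ve$ a small absolute constant.
\end{proof}

\begin{lemma}\label{lem:independence}
The following hold for every vertex $u$.
\begin{enumerate}
\item[$(i)$] $\displaystyle\sum_{S\in\calS_1(u)\cup\calS_2(u)}\frac{(p_up_S-p_{S\cup\{u\}})^2}{p_{S\cup\{u\}}}=O(p_u^2)$.
\item[$(ii)$] If $w\neq u$ lies in an edge with $u$, then $|p_up_w-p_{uw}|=O\left((p_up_{uw})^{3/4}\right)$.
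\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\ni u$ and $\emptyset\neq S\subseteq e\setminus\{u\}$. A matching that leaves $S$ uncovered either leaves $u$ uncovered or contains an edge $f\ni u$ other than $e$. Every such $f$ is disjoint from $S$, so deleting $f$ shows that
\[
p_S=p_u\,\E_u\left[I_S(1+X_u-I_{e\setminus\{u\}})\right].
\]
On the other hand, $p_{S\cup\{u\}}=p_u\E_uI_S=p_u^2\,\E_uI_S\,\E_u[1+X_u]$. Hence
\begin{equation}\label{eq:cov}
p_up_S-p_{S\cup\{u\}}=p_u^2\left(\Cov_u(I_S,X_u)-\E_uI_{e\setminus\{u\}}\right).
\end{equation}
Taking $a_S=\Cov_u(I_S,X_u)/\E_uI_S$ in \eqref{eq:link}, and applying the Cauchy--Schwarz inequality to $\Cov_u(\sum_Sa_SI_S,X_u)$, we get
\[
\sum_{S\in\calS_i(u)}\frac{\Cov_u(I_S,X_u)^2}{\E_uI_S}\leq2C_1\Var_uX_u .
\]
Since $\E_uI_{e\setminus\{u\}}\leq\E_uI_S$, it follows from \eqref{eq:cov} that the sum in $(i)$ is at most
\[
2p_u^3\left(4C_1\Var_uX_u+3\E_uX_u\right)=O(p_u^2).
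\]
For $(ii)$, take $S=\{w\}$ and put $q=\E_uI_S=p_{uw}/p_u\leq1$. By H\"older's inequality and Lemma~\ref{lem:moments}, $|\Cov_u(I_S,X_u)|=O(q^{3/4}p_u^{-1/2})$. So the right-hand side of \eqref{eq:cov} is $O(p_u^{3/2}q^{3/4})$, as required.
\end{proof}

\subsection{Regular hypergraphs}

From now on, $H$ is $d$-regular with $n$ vertices, and $d$ is large. Let $\alpha$ be the positive solution of $\alpha+d\alpha^3=1$, and put $\eta=\sqrt\alpha\log d$. Then
\[
\alpha=\left(1+O(d^{-1/3})\right)d^{-1/3},\qquad\eta=O(d^{-1/6}\log d).
\]
The recursion for the vacancy probabilities is unstable, so we cannot iterate it. We use a monotonicity identity instead.

\begin{lemma}\label{lem:stability}
We have $\displaystyle\sum_{v\in V(H)}\frac{(p_v-\alpha)^2}{\max\{p_v,\alpha\}}=O(\eta^2\alpha n)$.
\end{lemma}

\begin{proof}
Let $\Psi=\sum_v(p_v-\alpha)\log(p_v/\alpha)$. Each term of $\Psi$ is at least the corresponding term in the lemma, so it suffices to bound $\Psi$. Put $\pi_e=\prod_{v\in e}p_v$. By \eqref{eq:balance}, we have $p_v-\alpha=\sum_{e\ni v}(\alpha^3-p_e)$. Thus
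\begin{equation}\label{eq:monotone}
\Psi=\sum_e(\alpha^3-p_e)\log\frac{\pi_e}{\alpha^3}\leq\sum_e(\pi_e-p_e)\log\frac{\pi_e}{p_e}.
\end{equation}
The inequality holds term by term, because a term in the first sum is positive only if $\alpha^3$ lies between $p_e$ and $\pi_e$.

Let $\Lambda_v=1+\log(1/p_v)$. For an edge $e=\{u,v,w\}$, with its vertices ordered arbitrarily, put $x=p_up_{vw}/p_e$ and $y=p_vp_w/p_{vw}$. Then $\pi_e=xyp_e$, and we have $x\geq p_u$ and $y\geq p_v$. Write $\bar x=\max\{x,1\}$ and $\bar y=\max\{y,1\}$. We claim that
\begin{equation}\label{eq:elementary}
(xy-1)\log(xy)\leq2\Lambda_u^2(x-1)^2+2\Lambda_v^2\,\bar x\,(y-1)^2 .
\end{equation}
If $xy\leq1$, then the left-hand side is at most $2\log^2x+2\log^2y$. As $x\geq p_u$, we have $|\log x|\leq\Lambda_u|x-1|$, and similarly for $y$. If $xy\geq1$, we use $\log\bar x\leq(\bar x-1)/\sqrt{\bar x}$ and $\log\bar y\leq\bar y-1$ to bound the left-hand side by
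\[
\bigl((\bar x-1)+\bar x(\bar y-1)\bigr)\Bigl(\frac{\bar x-1}{\sqrt{\bar x}}+\bar y-1\Bigr)\leq\left((\bar x-1)+\sqrt{\bar x}\,(\bar y-1)\right)^2 .
\]
This gives \eqref{eq:elementary} in both cases.

Since $\bar xp_e\leq p_{vw}$, multiplying \eqref{eq:elementary} by $p_e$ yields
\[
(\pi_e-p_e)\log\frac{\pi_e}{p_e}\leq2\Lambda_u^2\frac{(p_up_{vw}-p_e)^2}{p_e}+2\Lambda_v^2\frac{(p_vp_w-p_{vw})^2}{p_{vw}} .
\]
The two fractions are terms of the sums in Lemma~\ref{lem:independence}$(i)$ for $u$ and $v$, and no term is used by two edges. So \eqref{eq:monotone} gives $\Psi\leq C\sum_vp_v^2\Lambda_v^2$ for an absolute constant $C\geq1$.

Let $K=\exp(8C)$. We always have $p_v\Lambda_v^2\leq2$. So if $p_v\geq K\alpha$, then
\[
Cp_v^2\Lambda_v^2\leq2Cp_v\leq\tfrac12(p_v-\alpha)\log(p_v/\alpha).
\]
If $p_v<K\alpha$, then $p_v^2\Lambda_v^2=O(\alpha^2\log^2d)$. Hence $\Psi\leq\Psi/2+O(\eta^2\alpha n)$, which completes the proof.
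\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
The hypothesis on $n$ says that $\eta^2n=o(d)$. By Lemma~\ref{lem:stability}, there is a set $B$ of $o(d)$ vertices such that $p_v=(1+o(1))\alpha$ uniformly over $v\notin B$.

We need two estimates. First, Lemma~\ref{lem:independence}$(i)$, \eqref{eq:balance} and the Cauchy--Schwarz inequality give $\sum_{e\ni u}|p_up_{e\setminus\{u\}}-p_e|=O(p_u)$. Using \eqref{eq:balance} again, we obtain
\begin{equation}\label{eq:recursion}
\frac1{p_u}=\sum_{e\ni u}p_{e\setminus\{u\}}+O(1)\qquad\text{for every }u\in V(H).
\end{equation}
Second, let $v$ and $w$ be distinct vertices of an edge with $p_v,p_w\leq2\alpha$. Lemma~\ref{lem:independence}$(ii)$ gives $p_{vw}\leq4\alpha^2+O((\alpha p_{vw})^{3/4})$, so $p_{vw}=O(\alpha^2)$. Substituting this back into Lemma~\ref{lem:independence}$(ii)$, we get
\begin{equation}\label{eq:pairindep}
p_{vw}=p_vp_w+O(\alpha^{9/4}).
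\end{equation}

Now let $u$ be any vertex. By linearity, all but $o(d)$ of the pairs $e\setminus\{u\}$ with $e\ni u$ are disjoint from $B$. By \eqref{eq:recursion} and \eqref{eq:pairindep}, we have $1/p_u\geq(1-o(1))d\alpha^2=(1-o(1))/\alpha$. Thus $p_u\leq(1+o(1))\alpha$ for every $u$. Consequently \eqref{eq:pairindep} applies to every pair in an edge and gives $p_{vw}\leq(1+o(1))\alpha^2$. By \eqref{eq:recursion}, we also have $1/p_u\leq(1+o(1))/\alpha$ for every $u$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:variance}

We keep the notation of Section~\ref{sec:vacancy}. Since $|U|=n-3|M|$, it suffices to study $|U|$. Call a vertex $v$ \emph{bad} if $p_v\notin[\alpha/2,2\alpha]$, and let $B$ be the set of bad vertices. A bad vertex contributes at least $\max\{p_v,\alpha\}/4$ to the sum in Lemma~\ref{lem:stability}. Hence
\begin{equation}\label{eq:bad}
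|B|=O(\eta^2n),\qquad\sum_{v\in B}p_v=O(\eta^2\alpha n),\qquad\E|U|=O(\alpha n).
\end{equation}
Let $G$ be the set of edges disjoint from $B$, and define
\[
R=\alpha\left(|A(M)\cap G|-|M\cap G|\right).
\]
Deleting an edge from a matching increases $|U|$ by three. The deletion bijection therefore shows that, for every function $\psi$,
\begin{equation}\label{eq:stein}
\E\left[R\,\psi(|U|)\right]=\alpha\,\E\left[|M\cap G|\left(\psi(|U|+3)-\psi(|U|)\right)\right].
\end{equation}
In particular, $\E R=0$. As $0\leq n-3|M\cap G|\leq|U|+3|B|$, we also have
\begin{equation}\label{eq:full}
\E\bigl|n-3|M\cap G|\bigr|=O(\eta^2n).
\end{equation}
The identity \eqref{eq:stein} is of the kind used in Stein's method. To apply it, we show that $R$ is close to $|U|-\E|U|$.

\begin{lemma}\label{lem:approx}
$\Var(|U|-R)=O(\eta^2\alpha n)$.
\end{lemma}

\begin{proof}
Let $X'_u=\sum_{u\in e\in G}I_{e\setminus\{u\}}$. By linearity, adding an available edge $f$ removes exactly $\sum_{u\in f}X'_u-2\cdot\mathbf 1[f\in G]$ edges from $A(M)\cap G$. Hence
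\[
\nabla_f(|U|-R)=\sum_{u\in f}(\alpha X'_u-1)-\alpha\mathbf 1[f\in G].
\]
Since $\E|A(M)|=\E|M|\leq n$, Proposition~\ref{prop:refined} gives
\begin{equation}\label{eq:error}
\Var(|U|-R)\leq C_1\sum_up_u\,\E_u(\alpha X'_u-1)^2+C_1\alpha^2n .
\end{equation}
If $u\in B$, then $X'_u=0$, so the bad vertices contribute $O(\eta^2\alpha n)$ by \eqref{eq:bad}.

Let $u\notin B$, and put $\theta_u=\sum_{u\in e\notin G}p_e\leq1$. By \eqref{eq:link}, we have $\Var_uX'_u\leq2C_1/p_u$. By \eqref{eq:balance},
\[
\alpha\E_uX'_u-1=\frac{\alpha-p_u}{p_u}-\alpha-\frac{\alpha\theta_u}{p_u}.
\]
As $p_u\in[\alpha/2,2\alpha]$, it follows that
\[
p_u\,\E_u(\alpha X'_u-1)^2=O\Bigl(\frac{(p_u-\alpha)^2}{\max\{p_u,\alpha\}}+\alpha^2+\alpha\theta_u\Bigr).
\]
Finally, $\sum_u\theta_u\leq3\E|M\setminus G|\leq3|B|$. The lemma now follows from \eqref{eq:error}, Lemma~\ref{lem:stability} and \eqref{eq:bad}.
\end{proof}

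\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma^2=\Var|U|$. By \eqref{eq:stein} with $\psi(x)=x$ and \eqref{eq:full}, we have $\Cov(R,|U|)=(1+O(\eta^2))\alpha n$. Together with Lemma~\ref{lem:approx}, this gives
\[
\sigma^2=\Cov(R,|U|)+\Cov(|U|-R,|U|)=\left(1+O(\eta^2)\right)\alpha n+O\left(\eta\sigma\sqrt{\alpha n}\right).
\]
Hence $\sigma^2=(1+O(\eta))\alpha n$. As $\Var|M|=\sigma^2/9$, this is the first assertion.

Linearity implies $n\geq2d+1$, so $\sigma\to\infty$. Let $Z=(|U|-\E|U|)/\sigma$ and $\varphi(t)=\E\exp(itZ)$. Lemma~\ref{lem:approx} gives $\E|Z-R/\sigma|=O(\eta)$. By \eqref{eq:stein} and \eqref{eq:full}, uniformly for $t$ in any bounded interval, we have
\begin{align*}
\varphi'(t)&=\frac i\sigma\,\E\left[R\exp(itZ)\right]+o(1)\\
&=\frac{i\alpha}\sigma\left(\exp(3it/\sigma)-1\right)\E\left[|M\cap G|\exp(itZ)\right]+o(1)\\
&=-\frac{\alpha n}{\sigma^2}\,t\varphi(t)+o(1)=-t\varphi(t)+o(1).
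\end{align*}
Thus the derivative of $\exp(t^2/2)\varphi(t)$ tends to zero uniformly on bounded intervals. Since $\varphi(0)=1$, we obtain $\varphi(t)\to\exp(-t^2/2)$ for every $t$. By L\'evy's continuity theorem, $Z$ converges in distribution to a standard normal variable. The normalized size of $M$ is $-Z$, which completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

For $k=3$, the two parts of Conjecture~\ref{conj:kk} have opposite answers. Lee's construction shows that the vacancy probability of a single vertex can be close to one. Theorem~\ref{thm:main} shows that such vertices do not affect the fluctuations of $|M|$ to first order.

Our proof is specific to $k=3$, and we do not treat larger $k$. Some restriction on $k$ is necessary in Theorem~\ref{thm:poincare}. Every graph of maximum degree six is the line graph of a linear $6$-graph, and Dyer, Frieze and Jerrum~\cite{DFJ} found such graphs on which the Glauber dynamics for independent sets is exponentially slow. For graphs of maximum degree five, correlation decay holds by the work of Weitz~\cite{Weitz}. We suspect that these line graphs are the worst case.

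\begin{conjecture}
Theorem~\ref{thm:poincare} holds, with a different absolute constant, for all linear $4$-graphs and all linear $5$-graphs.
\end{conjecture}

We do not expect the exponent $4/3$ in Theorem~\ref{thm:pointwise} to be optimal. It would be interesting to determine the smallest order, in terms of $d$, of a counterexample to Conjecture~\ref{conj:kk}$(a)$.

\end{document}
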